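\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{construction}{Construction}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Pfin}{\Pi^{(r)}_{\mathrm{fin}}}
\newcommand{\Pinf}{\Pi^{(r)}_{\infty}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\defn}[1]{\textbf{#1}}

\begin{document}

\title{On the computable reals that are Tur\'an densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which real numbers are Tur\'an densities of finite families of $r$-uniform hypergraphs. We show that for each $r\ge3$ there is a $\delta_r>0$ such that every real in $[1-\delta_r,1]$ that is computable in subexponential time is such a density. This covers all the algebraic numbers in the interval and many transcendental ones, and so answers a question of Fox. We also show that it is undecidable whether a finite family has a certain fixed rational Tur\'an density, and that the main theorem fails without a bound on the running time.
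\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Tur\'an density $\pi(\cF)$ of a family $\cF$ of $r$-uniform hypergraphs is the limit of the largest edge density of an $n$-vertex $r$-uniform hypergraph containing no member of $\cF$. Write $\Pfin$ for the set of Tur\'an densities of finite families, and $\Pinf$ for the set obtained when infinite families are allowed. For graphs, the Erd\H{o}s--Stone--Simonovits theorem shows that both sets consist of $1$ and the numbers $1-1/k$. For $r\ge3$ neither set is known; see \cite{Kee11} for a survey.

Chung and Graham \cite{CG98} conjectured that all members of $\Pfin$ are rational. This was disproved by Baber and Talbot \cite{BT12} and by Pikhurko \cite{Pik14}, and Liu and Pikhurko \cite{LP23} later found members of arbitrarily large algebraic degree. These examples come from finite patterns, possibly iterated, and so their densities are algebraic. Fox asked whether $\Pfin$ contains a transcendental number (see \cite{Pik14}). We know of no earlier answer for any $r$.

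More is known about infinite families. The set $\Pinf$ is the closure of $\Pfin$ and has the cardinality of the continuum \cite{Pik14}. Recently Liu and Pikhurko \cite{LP26} showed that it contains an interval $[1-\delta,1]$. Thus the countable set $\Pfin$ is dense near $1$, but this does not tell us whether any given number belongs to it. Here we show that, near $1$, it contains every number that can be computed reasonably quickly.

Our construction has a parallel in an idea of Ackerman, Avigad, Freer, Roy, and Rute \cite[\S5]{AAFRR}: a dense limit object can record a computation in a way that its averages hardly register. They give each program a block of a graphon. If the program halts at time $t$, the constant value on that block is exchanged for a two-valued pattern within $2^{-t}$ of it in cut norm. The averages remain computable, while the fine structure determines the halting problem.

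A Tur\'an problem has a similar division. The quantity being maximized is an average, whereas forbidden subgraphs can inspect fine structure. We record a run of a Turing machine by exchanging the neighbourhoods of certain pairs of vertices for other sets of the same measure, with later stages of the run occupying smaller blocks. Finitely many forbidden subgraphs check the record. The edge density does not depend on the intermediate steps, but only on the digits that the machine outputs, and these steer it to a prescribed value. The main work is to show that corrupting the record always loses more edges than it gains.

Several other ingredients have earlier sources. Adding a sparse structure to the parts of a multipartite hypergraph goes back to Frankl and R\"odl \cite{FR84}. Quadratic problems like the one we pass through appear in the work of Brown, Erd\H{o}s, and Simonovits \cite{BES73} and of R\"odl and Sidorenko \cite{RS95} on digraphs and multigraphs. Pikhurko \cite{Pik14} forbade all small hypergraphs that do not fit a construction and then argued by stability, as we do. Our greedy tuning of a continued fraction resembles Shearer's construction of limit points of spectral radii \cite{She89}. Enforcing a computation by local rules is the method of Wang tilings \cite{Ber66}, and our theorem is in the spirit of the description of entropies of shifts of finite type by Hochman and Meyerovitch \cite{HM10}.

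\subsection{Summary of main results}

Our main result is Theorem~\ref{main}: \emph{for every $r\ge3$ there is a $\delta_r>0$ such that every real in $[1-\delta_r,1]$ that is computable in subexponential time is the Tur\'an density of a finite family of $r$-uniform hypergraphs.} In particular, $\Pfin$ contains transcendental numbers for every $r\ge3$.

In Section~\ref{background} we recall Lagrangians and introduce boards, which are infinite edge-coloured complete graphs with weighted colours. In Section~\ref{transfer-sec} we turn any board with a certain rigidity property into a finite family of hypergraphs, whose Tur\'an density is an explicit affine function of the value of the board. In Section~\ref{board-sec} we build rigid boards with prescribed values from runs of a Turing machine.

We combine these results in Section~\ref{main-sec}, where we also obtain an undecidability result as a by-product. In Section~\ref{nec-sec} we note that every member of $\Pfin$ is computable in doubly exponential time, so that some restriction on the running time is needed.

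\subsection{Notation}

Throughout, $r\ge3$ is fixed, and an \defn{$r$-graph} is an $r$-uniform hypergraph. A \defn{homomorphism} of $r$-graphs is a map of vertices that sends every edge onto an edge. A \defn{clique} is a set of vertices all of whose $r$-subsets are edges.

We write $\N=\{0,1,\dots\}$, $\Z_M=\Z/M\Z$, and $(M)_r=M(M-1)\cdots(M-r+1)$. The $k$th elementary symmetric polynomial is $e_k$, with $e_0=1$. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm or the corresponding operator norm. For a vector $y$ and a set $S$ of indices, $y(S)=\sum_{i\in S}y_i$.

A real is \defn{computable in subexponential time} if some Turing machine, given $n$, outputs a rational within $2^{-n}$ of it in $2^{o(n)}$ steps. These reals form a field containing all polynomial-time computable reals, such as the real algebraic numbers and the constants $e$ and $\pi$.

\section{Lagrangians and boards}
\label{background}

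This section sets up the two optimization problems that we will compare.

\subsection{Lagrangians}

\begin{definition}
Let $G$ be an $r$-graph and $x$ a finitely supported probability vector on its vertices. The \defn{Lagrange polynomial}
\[
P_G(x)=r!\sum_{E\in G}\ \prod_{v\in E}x_v
\]
is the probability that $r$ independent samples from $x$ form an edge. The \defn{degree} $\deg_x(v)$ is the probability that $v$ forms an edge with $r-1$ independent samples.
\end{definition}

\begin{definition}
For a possibly infinite $r$-graph $T$, let $\cF_m(T)$ be the family of $r$-graphs on at most $m$ vertices, up to isomorphism, that have no homomorphism to $T$.
\end{definition}

This family is finite. An $r$-graph is $\cF_m(T)$-free exactly when each of its subgraphs on at most $m$ vertices has a homomorphism to $T$. The following lemma is standard (cf.\ \cite{FR84}).

\begin{lemma}
\label{lagrangian}
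Let $\cF=\cF_m(T)$.
\begin{enumerate}
\item[(a)] We have $\pi(\cF)\ge P_T(x)$ for every $x$.
\item[(b)] If $\pi(\cF)>\alpha$, then there are a finite $\cF$-free $r$-graph $G$ and a probability vector $x$ such that every pair of vertices lies in an edge, and $\deg_x(v)=P_G(x)>\alpha$ for every vertex $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Blow-ups of finite subgraphs of $T$ are $\cF$-free, which gives (a).

For (b), take an $\cF$-free $G$ with $\max P_G>\alpha$ and with as few vertices as possible, and let $x$ be a maximizer. By minimality, no maximizer has a zero coordinate. Hence the partial derivatives $r\deg_x(v)$ are all equal, and their $x$-average is $rP_G(x)$. If two vertices lay in no common edge, then $P_G$ would be affine under moving weight from one to the other, and some maximizer would have a zero coordinate.
\end{proof}

\subsection{Boards}

\begin{definition}
A \defn{palette} is a finite set $\cK$ of colours with positive weights $\mu=(\mu_k)_{k\in\cK}$. A \defn{coloured set} is a set $U$ with a colour $\chi(u,v)\in\cK$ for each unordered pair of distinct elements. An \defn{embedding} is an injective colour-preserving map. Given a finitely supported probability vector $x$ on $U$, its \defn{profile} $q\in[0,1]^\cK$ is defined by
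\[
q_k=\sum_{(u,v):\ u\ne v,\ \chi(u,v)=k}x_ux_v ,
\]
where the sum is over ordered pairs.
\end{definition}

\begin{definition}
A \defn{board} is a countable coloured set $\Gamma$. A finite coloured set is \defn{$m$-consistent} with $\Gamma$ if each of its subsets of size at most $m$ embeds in $\Gamma$.
\end{definition}

We want boards on which the supremum of $\mu\cdot q$ cannot be improved by a coloured set that is only locally like the board. We will need this in a stable form.

\begin{definition}
A board $\Gamma$ is \defn{$(C,m_0)$-rigid with value $V$} if there is a limit $q^*$ of profiles on $\Gamma$ such that $\mu\cdot q^*=V$ and
\begin{equation}
\label{rigid}
\mu\cdot q\le V-\|q-q^*\|^2/C
\end{equation}
for every profile $q$ on every coloured set that is $m_0$-consistent with $\Gamma$.
\end{definition}

\section{From boards to hypergraphs}
\label{transfer-sec}

In this section we convert a rigid board into a finite family of $r$-graphs. Fix a constant $C$ and a palette with integer weights. Let $W=\sum_k\mu_k$, and partition $\{1,\dots,W\}$ into sets $S_k$ with $|S_k|=\mu_k$. Constants in $O(\cdot)$ depend only on $r$, $C$, and the palette.

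\begin{construction}
Let $\Gamma$ be a board and let $M>2W+r$. The $r$-graph $T=T_M(\Gamma)$ has vertex set $\Z_M\times\Gamma$, and we call $\{i\}\times\Gamma$ its $i$th \defn{part}. Its edges are of two kinds:
\begin{enumerate}
\item[(i)] any $r$ vertices from $r$ different parts;
\item[(ii)] two distinct vertices $(i,u)$ and $(i,v)$, one vertex from a part with index in $i+S_{\chi(u,v)}$, and $r-3$ vertices from different parts with indices outside $\{i,i+1,\dots,i+W\}$.
\end{enumerate}
\end{construction}

When the parts have equal mass, two colours of equal weight contribute equally to the edge density, although a subgraph can tell them apart.

A clique of $T$ has at most two vertices in each part. If it has two in part $i$, then it has at most $r-3$ outside the parts $i,\dots,i+W$, and so has fewer than $M$ vertices. Therefore
\begin{equation}
\label{clique}
\text{every clique of size $M$ in $T$ has one vertex in each part.}
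\end{equation}

\subsection{The masses of the parts}

For a probability vector $y$ on $\Z_M$ and vectors $q^i\in[0,1]^\cK$, put
\[
E_i(y)=e_{r-3}\bigl((y_j)_{j\notin\{i,\dots,i+W\}}\bigr),
\qquad
\rho_i(y)=\frac{r!}{2}\,y_i^2E_i(y),
\]
and
\[
\Phi\bigl(y,(q^i)\bigr)=r!\,e_r(y)+\sum_{i\in\Z_M}\rho_i(y)\sum_{k\in\cK}q^i_k\,y(i+S_k).
\]
If $x$ gives mass $y_i$ to the $i$th part of $T$, and its normalized restriction to that part has profile $q^i$, then $P_T(x)=\Phi(y,(q^i))$. (When $y_i=0$, the choice of $q^i$ is immaterial.) Let $\bar y$ be the uniform vector. If $\mu\cdot q^i=V$ for all $i$, then $\Phi(\bar y,(q^i))$ equals
\begin{equation}
\label{alphaM}
\alpha_M(V)=A_M+B_MV,\quad\text{where}\quad
A_M=\frac{(M)_r}{M^r},\quad
B_M=\frac{r!}{2M^{r-1}}\binom{M-W-1}{r-3}.
\end{equation}

Unequal masses favour some colours over others. The next lemma shows that, because of \eqref{rigid}, this never pays for the edges of the first kind that are lost.

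\begin{lemma}
\label{balance}
There are $M_0$ and $c>0$, depending only on $r$, $C$, and the palette, with the following property. Let $M\ge M_0$, let $q^*\in[0,1]^\cK$, and let $V=\mu\cdot q^*$. If every $q^i$ satisfies \eqref{rigid}, then for every $y$,
\[
\Phi\bigl(y,(q^i)\bigr)\le\alpha_M(V)-c\|y-\bar y\|^2 .
\]
\end{lemma}

\begin{proof}
Put $d=y-\bar y$, so that $\sum_id_i=0$ and $\|d\|\le1$. Let $\theta\in(0,1)$ be a small constant, to be chosen last, and take $M$ so large that $1/M\le\theta$ and $A_M\ge1-\theta^3/2$.

The quantity $\Phi$ is at most the probability that no value occurs three times among $r$ independent samples from $y$. So if some $y_i$ exceeds $\theta$, then $\Phi\le1-\theta^3\le\alpha_M(V)-\theta^3\|d\|^2/2$.

Now suppose that all $y_i\le\theta$. Write $\Phi=r!\,e_r(y)+R(y)+\sum_i\rho_i(y)\Delta_i$, where
\[
R(y)=\sum_i\rho_i(y)\sum_kq^*_k\,y(i+S_k),\qquad
\Delta_i=\sum_k(q^i_k-q^*_k)\,y(i+S_k).
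\]
We bound the three terms in turn.

Maclaurin's inequalities give $e_r(y)/\binom Mr\le M^{2-r}e_2(y)/\binom M2$. Since $2e_2(y)=1-1/M-\|d\|^2$, it follows that
\begin{equation}
\label{term1}
r!\,e_r(y)\le A_M(1-\|d\|^2)\le A_M-\|d\|^2/2 .
\end{equation}

Next consider $R$ on the segment $\bar y+\tau d$ for $0\le\tau\le1$, on which all coordinates are at most $\theta$. Primes denote derivatives in $\tau$. As $R$ is invariant under rotations of $\Z_M$, its partial derivatives at $\bar y$ are equal, and so $R'=0$ at $\tau=0$.

By Newton's identities, $E_i$ is a fixed polynomial in the first $r-3$ power sums of its variables. Each of these power sums lies in $[0,1]$, has first derivative $O(\|d\|)$, and has second derivative $O(\|d\|^2)$. (For the first power sum, note that it equals $1-y_i-\dots-y_{i+W}$.) Hence $E_i=O(1)$, $E_i'=O(\|d\|)$, and $E_i''=O(\|d\|^2)$. For fixed $j$, the monomials $f_i=y_i^2y_{i+j}$ satisfy
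\[
\sum_i|f_i|\le\theta,\qquad\sum_i|f_i'|\le3\theta\|d\|,\qquad\sum_i|f_i''|\le6\theta\|d\|^2,
\]
by the Cauchy--Schwarz inequality. Now $R$ is a combination, with bounded coefficients, of the sums $\sum_if_iE_i$ for $1\le j\le W$. Thus $R''=O(\theta)\|d\|^2$, and
\begin{equation}
\label{term2}
R(y)\le B_MV+O(\theta)\|d\|^2 .
\end{equation}

Finally, let $D_i=\sum_{j=1}^W|d_{i+j}|$, so that $\sum_iD_i^2\le W^2\|d\|^2$. Since $y(i+S_k)=\mu_k/M+d(i+S_k)$, inequality \eqref{rigid} gives
\[
\Delta_i\le-\frac{\|q^i-q^*\|^2}{CM}+\|q^i-q^*\|\,D_i\le\frac{CM}{4}D_i^2 .
\]
We also have $\Delta_i\le W\theta$ and $0\le\rho_i\le r!\,y_i^2$. If $y_i\le2/M$, the first bound on $\Delta_i$ gives $\rho_i\Delta_i\le O(\theta)D_i^2$. Otherwise $y_i\le2d_i$, and the second gives $\rho_i\Delta_i\le O(\theta)d_i^2$. Hence $\sum_i\rho_i\Delta_i\le O(\theta)\|d\|^2$.

Together with \eqref{term1} and \eqref{term2}, this shows that $\Phi\le\alpha_M(V)-\|d\|^2/4$ once $\theta$ is small enough.
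\end{proof}

\subsection{Finitely many forbidden subgraphs}

We now show that a dense $r$-graph that is locally like $T$ splits into $M$ parts, each of which is locally like the board.

\begin{theorem}
\label{transfer}
There is an $M_1$, depending only on $r$, $C$, and the palette, such that for every $M\ge M_1$ there is an integer $m_*$ with the following property. If $\Gamma$ is any $(C,m_0)$-rigid board with value $V$, and $m\ge m_*m_0^2$, then
\[
\pi\bigl(\cF_m(T_M(\Gamma))\bigr)=\alpha_M(V).
\]
\end{theorem}

\begin{proof}
Take $M\ge M_0$ so large that $M>2W+r$ and
\begin{equation}
\label{gap}
A_M\Bigl(1-\frac{r-1}{M-1}\Bigr)+2WB_M\le A_M-\frac1M .
\end{equation}
This is possible because $A_M\to1$ and $B_M=O(M^{-2})$. Write $T=T_M(\Gamma)$ and $\alpha=\alpha_M(V)$. Giving each part mass $1/M$ and a profile close to $q^*$, we obtain $\pi(\cF_m(T))\ge\alpha$ from Lemma~\ref{lagrangian}(a).

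Suppose that the inequality is strict, and take $G$ and $x$ from Lemma~\ref{lagrangian}(b). Below, $o(1)$ denotes a quantity that tends to $0$ as $m\to\infty$, at a rate depending only on $r$, $M$, and $c$.

\emph{Step 1: a reference clique.}
Draw $v_1,\dots,v_m$ independently from $x$, and choose a homomorphism $\varphi$ from the subgraph that they span to $T$. Let $y_i$ be the proportion of indices $j$ for which $\varphi(v_j)$ lies in part $i$. Apply Lemma~\ref{balance} to the empirical distribution of the $\varphi(v_j)$. It shows that the proportion of $r$-sets of indices that give an edge of $T$ is at most $\alpha-c\|y-\bar y\|^2+o(1)$. These include the $r$-sets that give an edge of $G$, whose expected proportion is $P_G(x)>\alpha$. Call an $r$-set \emph{lost} if it gives an edge of $T$ but not of $G$. Then both $\|y-\bar y\|^2$ and the proportion of lost $r$-sets have expectation $o(1)$.

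Choose $M+1$ distinct indices at random. The corresponding vertices $w_1,\dots,w_M,v$ are independent samples from $x$. With probability $1-o(1)$, no $r$-set of these indices is lost. With probability at least $M!/M^M-o(1)$, the $\varphi(w_j)$ lie in different parts. So the $w_j$ form a clique of size $M$ with probability at least $M!/M^M-o(1)$. If they do, then by \eqref{clique} some $\varphi(w_j)$ shares a part with $\varphi(v)$. If moreover no $r$-set is lost, then replacing this $w_j$ by $v$ gives another clique of size $M$.

By averaging, $G$ has a clique $Q$ of size $M$ such that a set of vertices $v$ of mass $1-o(1)$ is \emph{regular}, meaning that $v$ can replace some element of $Q$ to give a clique of size $M$.

\emph{Step 2: types of regular vertices.}
Let $m_1=\lfloor(m-M)/M!\rfloor$. We claim that there is a bijection $\sigma\colon Q\to\Z_M$ such that, for every set $X$ of at most $m_1$ vertices, some homomorphism $G[Q\cup X]\to T$ sends each $w\in Q$ to part $\sigma(w)$. Otherwise, choose a counterexample $X$ for each $\sigma$. The union of these sets with $Q$ has at most $m$ vertices, and by \eqref{clique} it has no homomorphism to $T$, which is a contradiction.

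Call the homomorphisms that agree with $\sigma$ in this way \emph{aligned}. If $v$ can replace $w\in Q$, then by \eqref{clique} every aligned homomorphism defined at $v$ sends it to part $\sigma(w)$. We call $\sigma(w)$ the \emph{type} of $v$.

Repeat the first computation of Step~1 with $m_1$ samples from $x$ conditioned to be regular, and with an aligned homomorphism. The expected proportion of edges of $G$ is at least $\alpha-o(1)$, so again $\|y-\bar y\|^2$ has expectation $o(1)$. Hence the regular vertices of each type have mass $1/M+o(1)$.

\emph{Step 3: types of all vertices.}
Call an $r$-element multiset in $\Z_M$ \emph{admissible} if its elements are distinct, or if it consists of $i,i,i+j$ with $1\le j\le W$ and $r-3$ distinct elements outside $\{i,\dots,i+W\}$. Say that $i$ is \emph{compatible} with a vertex $v$ if, whenever $v$ forms an edge with $r-1$ regular vertices, their types together with $i$ are admissible.

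Suppose that two indices $i\ne i'$ are compatible with $v$. Let $J$ consist of $r-1$ independent uniform elements of $\Z_M$. Up to $o(1)$, the degree of $v$ is at most the probability that $J$ becomes admissible both on adding $i$ and on adding $i'$. The probability that $J$ has distinct elements and avoids $i$ and $i'$ is $A_M(1-\frac{r-1}{M-1})$. In every other case, one of the two multisets has a repeated element. By rotational symmetry, each of them is admissible with a repeated element with probability $WB_M$. So \eqref{gap} gives $\deg_x(v)\le A_M-1/M+o(1)$. For large $m$ this contradicts $\deg_x(v)>\alpha\ge A_M$.

Thus at most one index is compatible with $v$. For each incompatible index choose an edge that witnesses this, and let $X_v$ be the union of these edges, so that $|X_v|\le Mr$. Aligned homomorphisms defined on $X_v\cup\{v\}$ exist, and each sends $v$ to a compatible part. So exactly one index is compatible with $v$, and we call it the type of $v$. By adjoining the sets $X_v$, we see that every set of at most $m_1/(Mr+1)$ vertices has a homomorphism to $T$ that \emph{respects types}, sending each vertex to the part given by its type.

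\emph{Step 4: colours.}
Let $U_i$ be the set of vertices of type $i$, and let $u,v\in U_i$ be distinct. Some edge of $G$ contains both. A homomorphism that respects types sends this edge to one of the second kind. So exactly one of its vertices has type in $i+\{1,\dots,W\}$, say in $i+S_k$. Every such homomorphism defined on the edge sends $u$ and $v$ to distinct elements of $\{i\}\times\Gamma$ whose pair has colour $k$. Applying this to the union of two edges shows that $k$ does not depend on the edge. Give $\{u,v\}$ the colour $k$.

Given at most $m_0$ elements of $U_i$, adjoin an edge through each pair of them. The resulting set has at most $rm_0^2$ vertices. If $m_*$ is large enough, it has a homomorphism that respects types, and this embeds the given elements in $\Gamma$. So $U_i$ is $m_0$-consistent with $\Gamma$.

Now let $y_i=x(U_i)$, and let $q^i$ be the profile of the normalized restriction of $x$ to $U_i$, or $q^*$ if $y_i=0$. Every edge of $G$ is counted in $\Phi(y,(q^i))$. Lemma~\ref{balance} therefore gives $P_G(x)\le\alpha$, a contradiction.
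\end{proof}

\section{Boards that record a computation}
\label{board-sec}

It remains to find rigid boards with prescribed values. The palette and the constant $C$ must not depend on the value, since they determine $M_1$ in Theorem~\ref{transfer}.

\begin{theorem}
\label{boards}
There are a palette with rational weights, a constant $C$, and a closed interval $I_0$ of positive length with the following property. For every $V\in I_0$ that is computable in subexponential time, there are an $m_0$ and a $(C,m_0)$-rigid board with value $V$.
\end{theorem}

The proof occupies this section. We use the constants
\[
z=10^{-3},\qquad\omega=z^{12},\qquad D=128/\omega ,
\]
and we call the elements of $\{1,\dots,D\}$ \defn{digits}.

\subsection{The board}

The underlying set is $\Gamma=\N\times\Z$, whose elements we call \defn{cells}. The cell $(t,p)$ stands for position $p$ at time $t$. Two cells are \defn{adjacent} if they differ by $(\pm1,0)$ or $(0,\pm1)$.

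We also arrange the cells in a tree with root $o=(0,0)$. The \defn{parent} of $v=(t,p)\ne o$ is
\[
v^-=\begin{cases}(\lfloor t/2\rfloor,\lceil p/2\rceil)&\text{if }p\le0,\\(t,p-1)&\text{if }p>0,\end{cases}
\]
and we put $o^-=o$. Thus the half $p\le0$ is a quadtree, and a path hangs from each cell $(t,0)$. The \defn{spine} is the set $\{(0,p):p>0\}$.

Write $|v|$ for the depth of $v$ in this tree. For $p\le0$, we have $|(t,p)|\le n$ exactly when $t,|p|<2^n$. For $p>0$, we have $|(t,p)|=|(t,0)|+p$. Every cell has at most five children.

The \defn{shape} of $v=(t,p)$ is
\[
\gamma(v)=\bigl(|v|\bmod3,\ t\bmod8,\ p\bmod8,\ \min(t,2),\ \operatorname{sign}p\bigr).
\]
For $p\le0$, the children of $v$ are the cells $(2t+i,2p-j)\ne o$ with $i,j\in\{0,1\}$, together with $(t,1)$ if $p=0$. For $p>0$, the only child is $(t,p+1)$. Consequently:
\begin{enumerate}
\item[(S)] Siblings have different shapes, and the shape of a cell determines the set of shapes of its children.
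\end{enumerate}
Adjacency of distinct cells $u=(t,p)$ and $v=(t',p')$ obeys the following recursion.
\begin{enumerate}
\item[(A1)] If $p,p'\le0$, then $u$ and $v$ are adjacent if and only if $u^-$ and $v^-$ are equal or adjacent and $u-v$ is congruent modulo $8$ to $(\pm1,0)$ or $(0,\pm1)$.
\item[(A2)] If $p,p'>0$, then $u$ and $v$ are adjacent if and only if $u^-$ and $v^-$ are.
\item[(A3)] If $p>0\ge p'$, then $u$ and $v$ are adjacent if and only if $v=u^-$.
\end{enumerate}
For (A1), note that if $u^-$ and $v^-$ are equal or adjacent, then both coordinates of $u-v$ lie in $[-3,3]$.

Fix a universal Turing machine with polynomial simulation overhead and a single tape, whose positions are the integers $p\le0$. The head starts at $0$, and the input is a nonempty word without blanks that ends at $0$. The machine \emph{emits} a digit by entering a corresponding state with its head at $0$. It emits nothing at times $0$ and $1$. Call a sequence $a_1,a_2,\dots$ of digits \defn{fast} if on some input the machine emits exactly this sequence, with $a_p$ emitted at a time $t_p=2^{o(p)}$.

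\begin{construction}
Fix a fast sequence and an input that produces it. For $p\le0$, let $s(t,p)$ consist of the symbol in position $p$ at time $t$, together with the state if the head is there. Put $a(t,p)=0$ for these cells. For $p>0$, let $s(t,p)$ consist of the digit emitted at time $t$, if any, together with a bit that is $1$ when $t_p\le t$. Put $a(t,p)=a_p$ for these cells. The \defn{label} of a cell $v$ is
\[
\ell(v)=\bigl(\gamma(v),s(v),a(v)\bigr).
\]
The colour of a pair of distinct cells has three components:
\begin{itemize}
\item a \defn{root flag}, which is set if the pair contains $o$;
\item a \defn{grid flag}, which is set if the cells are adjacent;
\item a \defn{tag}, which is $\ell(v)$ if the pair is $\{v^-,v\}$, and is absent otherwise.
\end{itemize}
The palette consists of all formally possible such triples, and so does not depend on the sequence. The \defn{bonus} of a label $(\gamma,s,a)$ is $z^6a/D$ if $\gamma$ says that $t=0$ and $p>0$, and is $z$ otherwise. The weight of a colour is $1$, plus $1$ if its root flag is set, plus the bonus of its tag if it has one.
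\end{construction}

Neither $s$ nor the grid flag affects any weight. They serve only to make the digits checkable, through the following local rules.
\begin{enumerate}
\item[(R1)] If $p<0$ and $s(0,p)$ is blank, then so is $s(0,p-1)$.
\item[(R2)] If $t\ge1$ and $p\le0$, then $s(t,p)$ is a fixed function of the values $s(t-1,p')$ with $|p'-p|\le1$ and $p'\le0$.
\item[(R3)] Let $p>0$. If $t\le1$, then $s(t,p)$ has no digit and its bit is $0$. If $t\ge2$, then $s(t,p)$ is a fixed function of the shapes and $s$-values of $(t,p-1)$, $(t-1,p-1)$, and $(t-1,p)$.
\item[(R4)] Let $p>0$ and $t\ge1$. Then $a(t,p)=a(t-1,p)$. If the bits of $s(t-1,p)$ and $s(t,p)$ differ, then $a(t,p)$ is the digit of $s(t,p)$.
\end{enumerate}
In (R3), the emitted digit is read from $s(t,p-1)$. If there is none, the bit is copied from $(t-1,p)$. If there is one, the bit is copied from $(t-1,p-1)$, or is $1$ when $p=1$.

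Choose $n_0\ge4$ so that the input cells and the first blank cell to their left have depth at most $n_0$, and so that
\begin{equation}
\label{n0}
|(t_p,p)|\le\tfrac32p-1\qquad\text{for all }p\ge n_0 .
\end{equation}
This is possible because $t_p=2^{o(p)}$. Put $m_0=3n_0+3$.

\subsection{Consistent coloured sets}

In this subsection, $U$ is a finite coloured set that is $m_0$-consistent with $\Gamma$, has at least three elements, and has a pair whose root flag is set.

Adding a third element to such a pair gives a triple with exactly two root-flagged pairs. We call this triple the \emph{anchor}, and we write $o$ for the element common to those two pairs. Every embedding of a set containing the anchor sends $o$ to the root. In particular, the root-flagged pairs of $U$ are exactly those that contain $o$. Let $U^\circ$ be the component of $o$ in the graph of tagged pairs.

\begin{lemma}
\label{geometry}
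The set $U^\circ$ can be identified with a subset of $\Gamma$ that is closed under taking parents, with $o$ as the root, so that the following hold.
\begin{enumerate}
\item[(a)] The tagged pairs in $U^\circ$ are the pairs $\{v^-,v\}$ with $v\ne o$. The tag $\ell'(v)$ that such a pair has in $U$ has shape component $\gamma(v)$. We also put $\ell'(o)=\ell(o)$.
\item[(b)] For every $X\subseteq U^\circ$ with $|X|\le n_0$, there is an embedding $\varphi$ of $X\cup\{v^-:v\in X\}$, coloured as in $U$, into $\Gamma$ such that $\varphi(v^-)=\varphi(v)^-$ and $\ell(\varphi(v))=\ell'(v)$ for all $v\in X$.
\item[(c)] A pair in $U^\circ$ has its grid flag set in $U$ if and only if its cells are adjacent.
\end{enumerate}
\end{lemma}

\begin{proof}
Define the \emph{residue} of a tagged pair to be the depth modulo $3$ recorded in its tag. Consider two consecutive steps of a non-backtracking walk in the tree $\Gamma$. The residue changes by $+1$ if both steps lead away from the root, by $-1$ if both lead towards it, and by $0$ otherwise. So:
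\begin{enumerate}
\item[($*$)] If the residue changes by $+1$, then both steps, and all later steps, lead away from the root.
\end{enumerate}

Let $o=v_0,\dots,v_k$ be a non-backtracking walk along tagged pairs of $U$. We claim that there is a path $o=u_0,\dots,u_k$ in $\Gamma$, leading away from the root, such that the tag of $\{v_{i-1},v_i\}$ has shape component $\gamma(u_i)$ for each $i$. By (S), such a path is unique.

For $k\le2$, embed the walk together with the anchor. For $k\ge3$, we have $u_0,\dots,u_{k-1}$ by induction. Take an embedding $\varphi$ of $\{v_{k-3},\dots,v_k\}$. By ($*$), the cell $\varphi(v_{k-1})$ is a child of $\varphi(v_{k-2})$, and so has shape $\gamma(u_{k-1})$, and $\varphi(v_k)$ is a child of $\varphi(v_{k-1})$. By (S), the cell $u_{k-1}$ has a child $u_k$ with the shape of $\varphi(v_k)$. This proves the claim.

In particular, the residue increases by $1$ at each step of such a walk. If $U^\circ$ contained a cycle, two such walks would end at the same element with different last pairs. Each could be continued along the last pair of the other, so each of the two residues would exceed the other by $1$ modulo $3$. This is impossible. Hence $U^\circ$ is a tree rooted at $o$, and we define $v^-$ and $\ell'(v)$ using this tree.

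To prove (b), embed $X$ together with its parents, its grandparents, and the anchor. The anchor gives the conclusion for $v$ of depth at most $1$, and ($*$) gives it for the others.

Map each $v\in U^\circ$ to the last cell of the path supplied by the claim. This map preserves depths and parents. By (b) and (S), the tags of siblings in $U^\circ$ have different shape components, so the map is injective. This gives the identification and (a).

We prove (c) for a pair $\{u,v\}$ by induction on $|u|+|v|$. Apply (b) with $X=\{u,v\}$. The grid flag of $\{u,v\}$ is set in $U$ exactly when $\varphi(u)$ and $\varphi(v)$ are adjacent. The map $\varphi$ is injective and preserves the shapes and parents of $u$ and $v$. By induction, $\varphi(u^-)$ and $\varphi(v^-)$ are adjacent exactly when $u^-$ and $v^-$ are. So (A1)--(A3) give the same answer for $\{\varphi(u),\varphi(v)\}$ as for $\{u,v\}$.
\end{proof}

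Thus the colouring of $U^\circ$ can differ from that of $\Gamma$ only in the last two components of its tags $\ell'=(\gamma,s',a')$. We next show that an error in a tag requires a missing cell that is not much deeper.

\begin{lemma}
\label{honest}
Suppose that $U^\circ$ contains every cell outside the spine of depth at most $n$. Then $\ell'(v)=\ell(v)$ for every $v\in U^\circ$ with $|v|\le2n/3$.
\end{lemma}

\begin{proof}
We may assume that $n\ge1$, so that $|v|\le2n/3$ implies $|v|\le n-1$. We begin with two consequences of Lemma~\ref{geometry}(b).

First, $\ell'(v)=\ell(v)$ for every $v\in U^\circ$ with $|v|\le n_0$. Indeed, let $X$ consist of $v$ and its ancestors other than $o$. By (S) and induction on depth, $\varphi$ is the identity on $X$.

Second, $s'$ and $a'$ obey each instance of (R1)--(R4) whose cells all lie in $U^\circ$. Such an instance involves at most four cells, and these are connected under adjacency. The map $\varphi$ preserves their adjacencies by Lemma~\ref{geometry}(c), and it preserves their coordinates modulo $8$. So it acts on them as a translation. Since it preserves shapes, it takes them to an instance of the same rule.

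These two facts and (R1) show that $s'=s$ at the cells $(0,p)$ with $-2^n<p\le0$. By (R2) and induction on $t$, we get $s'=s$ whenever $p\le0$ and $t+|p|<2^n$. This covers all cells with $p\le0$ of depth at most $n-1$. For $p>0$ and $t\ge2$, rule (R3) refers only to earlier cells that lie outside the spine and are no deeper than $(t,p)$. So $s'=s$ at all cells of $U^\circ$ of depth at most $n-1$.

Now let $v=(t,p)\in U^\circ$ have depth at most $2n/3$. If $p\le0$, then $a'(v)=0$ by Lemma~\ref{geometry}(b). If $0<p<n_0$, then $(1,p)$ has depth $p+1\le\min(n,n_0)$, and so $a'(1,p)=a_p$. If $p\ge n_0$, then $(t_p,p)$ has depth at most $n-1$ by \eqref{n0}. As $t_p\ge2$, rule (R4) gives $a'(t_p,p)=a_p$. In each of the last two cases, all cells of column $p$ between the cell just found and $v$ lie in $U^\circ$. So (R4) gives $a'(v)=a_p$.
\end{proof}

\subsection{Prescribing the value}

For $v\ne o$, let $w_v$ be the bonus of $\ell(v)$. Let $A$ be the symmetric operator on $\ell^2(\Gamma)$ with entry $w_v$ at each pair $\{v^-,v\}$ and all other entries zero. The tree has maximum degree at most $6$, so $\|A\|\le6z$. Let $\mathbf 1_o$ be the indicator of $o$, let $P_o$ be the orthogonal projection onto it, and put $L=I+2P_o-A$. A finitely supported probability vector $x$ on $\Gamma$ with profile $q$ satisfies
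\begin{equation}
\label{form}
\mu\cdot q=(1-\|x\|^2)+2x_o(1-x_o)+\ip x{Ax}=1+2x_o-\ip x{Lx}.
\end{equation}
The right-hand side is maximized over $\ell^2(\Gamma)$ by the solution of $L\psi=\mathbf 1_o$, where it equals $1+\psi_o$. We now choose the digits so that this number is the one we want.

\begin{lemma}
\label{tuning}
There is a closed interval $I_0\subseteq[\frac43,\frac32]$ of positive length with the following property. For every $V\in I_0$ that is computable in subexponential time, there is a fast sequence of digits for which $L\psi=\mathbf 1_o$ has a positive solution with $1+\psi_o=V$. Moreover,
\begin{enumerate}
\item[(a)] $\psi_v\le\frac12(2z)^{|v|}$ for every cell $v$;
\item[(b)] $\psi_v\ge\frac13z^{|v|}$ for every cell $v$ outside the spine;
\item[(c)] $\psi_{(0,p)}\le\frac12z^{3p}$ for every $p\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $g\colon\Gamma\setminus\{o\}\to[1,2]$ satisfies
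\begin{equation}
\label{schur}
\frac1{g(v)}=1-\sum_{u\text{ a child of }v}w_u^2\,g(u).
\end{equation}
Define
\[
\psi_o=\Bigl(3-\sum_{u\text{ a child of }o}w_u^2\,g(u)\Bigr)^{-1},\qquad
\psi_v=w_v\,g(v)\,\psi_{v^-}\quad(v\ne o).
\]
Then $\frac13\le\psi_o\le\frac12$, and (a)--(c) follow, since $w_v=z$ outside the spine and $0<w_v\le z^6$ on it. There are at most $5^j$ cells of depth $j$, so $\psi\in\ell^2(\Gamma)$. We have $(L\psi)_o=1$, and $(L\psi)_v=\psi_v/g(v)-w_v\psi_{v^-}=0$ for $v\ne o$. So it suffices to find suitable digits and a suitable $g$.

By the intermediate value theorem, we can successively find $g_+,g_-,g_0\in[1,2]$ with
\[
\frac1{g_+}=1-z^2g_+,\qquad
\frac1{g_-}=1-4z^2g_-,\qquad
\frac1{g_0}=1-z^2(2g_0+2g_-+g_+).
\]
These numbers are algebraic. Outside the spine, let $g(t,p)$ be $g_+$, $g_-$, or $g_0$ according to the sign of $p$. Then \eqref{schur} holds there. The children of $o$ outside the spine are $(1,0)$, $(0,-1)$, and $(1,-1)$. Accordingly, put $\kappa=z^2(g_0+2g_-)$ and
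\[
H=\Bigl[\frac\omega4,\frac\omega2\Bigr],\qquad
I_0=\Bigl\{1+\frac1{3-\kappa-h}:h\in H\Bigr\}.
\]

Given $V$, let $h_1\in H$ be the corresponding value of $h$. It is computable in subexponential time. We will choose digits $a_p$ so that the numbers
\[
h_{p+1}=1-\frac{\omega a_p^2/D^2}{h_p}
\]
stay in $H$. The values $\omega a^2/D^2$ divide $[0,\omega]$ into intervals of length at most $2\omega/D=\omega^2/64$. So from an approximation to $h_p$ within $\omega^2/64$, we can find a digit $a_p$ with
\[
\bigl|\omega a_p^2/D^2-h_p(1-3\omega/8)\bigr|\le\omega^2/32 .
\]
Dividing by $h_p\ge\omega/4$ gives $|h_{p+1}-3\omega/8|\le\omega/8$, as required.

Each map $h_p\mapsto h_{p+1}$ is one of finitely many rational M\"obius transformations, and has derivative at most $64/\omega$ on $[\omega/8,\omega]$. Hence the approximation to $h_p$ can be computed in polynomial time from $a_1,\dots,a_{p-1}$ and an approximation to $h_1$ with $O(p)$ bits of precision. The sequence is therefore fast.

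Finally, put $g(0,p)=1/(1-h_{p+1})\in[1,2]$ for $p>0$. Since $w_{(0,p)}^2=\omega a_p^2/D^2$, we have $w_{(0,p)}^2\,g(0,p)=h_p$. So \eqref{schur} holds on the spine, and $\psi_o=1/(3-\kappa-h_1)=V-1$.
\end{proof}

\subsection{Rigidity}

We can now compare what is lost by omitting a cell with what can then be gained by changing the digits.

\begin{proof}[Proof of Theorem~\ref{boards}]
Take the sequence and the vector $\psi$ given by Lemma~\ref{tuning}, and the corresponding board $\Gamma$ and integer $m_0$. In this proof, constants in $O(\cdot)$ are absolute. In particular, they do not depend on $V$ or $m_0$.

Call a colour \emph{sparse} if it has a tag or its grid flag is set. In $\Gamma$, every cell lies in at most $6$ tagged pairs and at most $10$ pairs of sparse colour. The same is then true in every $m_0$-consistent coloured set. Exactly two colours are not sparse. If the root-flagged pairs are those containing $o$, then their two coordinates in a profile are determined by the others through
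\begin{equation}
\label{totals}
\sum_kq_k=1-\|x\|^2,\qquad
\sum_{k\text{ root-flagged}}q_k=2x_o(1-x_o).
\end{equation}

By Lemma~\ref{tuning}(a), we have $\sum_v\psi_v\le\frac12\sum_j(10z)^j<1$. Truncate $\psi$ to a large finite set, and spread the remaining mass evenly over many further cells. This gives finitely supported probability vectors that converge to $\psi$ in $\ell^2$. For sparse $k$, let $N_k$ be the adjacency operator of the pairs of colour $k$ in $\Gamma$, so that $\|N_k\|\le10$. The profiles converge to a vector $q^*$ that has $q^*_k=\ip\psi{N_k\psi}$ for sparse $k$, and that satisfies \eqref{totals} with $\psi$ in place of $x$. By \eqref{form}, $\mu\cdot q^*=1+\psi_o=V$.

Now let $U$ be $m_0$-consistent with $\Gamma$, and let $x$ be a probability vector on $U$ with profile $q$. If no root flag is set, then $\mu\cdot q\le1-(1-6z)\|x\|^2\le1$. If $|U|\le2$, then $\mu\cdot q\le(2+z)/2$. In both cases $V-\mu\cdot q\ge\frac14$, while $\|q-q^*\|^2\le2$. So \eqref{rigid} holds for any $C\ge8$.

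Otherwise Lemmas~\ref{geometry} and~\ref{honest} apply. Identify $U^\circ$ with a subset of $\Gamma$, and let $U'=U\setminus U^\circ$. Extend $x$ and $\psi$ by zero to the disjoint union $\Gamma\sqcup U'$, and put
\[
\varepsilon=\|x-\psi\| .
\]
Let $n$ be the largest integer such that $U^\circ$ contains every cell outside the spine of depth at most $n$. Then $x$ vanishes at some cell of depth $n+1$ outside the spine, so Lemma~\ref{tuning}(b) gives
\begin{equation}
\label{loss}
\varepsilon\ge z^{n+1}/3 .
\end{equation}

\emph{The value.}
Let $A'$ be the matrix of bonuses of the tagged pairs in $U'$, and put $\widetilde L=L\oplus(I-A')$. Then $\widetilde L\ge(1-6z)I$ and $\widetilde L\psi=\mathbf 1_o$. No tagged pair joins $U^\circ$ to $U'$. Let $F$ be the matrix of bonuses on $U^\circ$ as coloured in $U$, minus the matrix of bonuses on $U^\circ$ as coloured in $\Gamma$. As in \eqref{form},
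\[
\mu\cdot q=1+2x_o-\ip x{\widetilde Lx}+\ip x{Fx}
=V-\ip{x-\psi}{\widetilde L(x-\psi)}+\ip x{Fx}.
\]

Put $j=\lfloor2n/3\rfloor$ and $Y=\{(0,p):p\ge j\}$. The shapes in the tags are correct, so only a tag on the spine can have the wrong bonus. By Lemma~\ref{honest}, $F$ is therefore supported on consecutive pairs of cells of $Y$, and $\|F\|\le2z^6$. Since $3j\ge n-1$, Lemma~\ref{tuning}(c) and \eqref{loss} give
\[
\|\psi|_Y\|\le z^{3j}\le z^{n-1}\le3\varepsilon/z^2 .
\]
Hence $\|x|_Y\|\le4\varepsilon/z^2$ and $\ip x{Fx}\le32z^2\varepsilon^2$. We conclude that
\begin{equation}
\label{value}
\mu\cdot q\le V-(1-6z-32z^2)\,\varepsilon^2\le V-\varepsilon^2/2 .
\end{equation}

\emph{The profile.}
Let $k$ be sparse, and let $N'_k$ be the adjacency operator of the pairs of colour $k$ in $U$. Let $\psi^\circ$ equal $\psi$ on $U^\circ$ and zero elsewhere. As $x$ vanishes on $\Gamma\setminus U^\circ$, both $\|x-\psi^\circ\|$ and $\|\psi-\psi^\circ\|$ are at most $\varepsilon$. Therefore
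\[
q_k=\ip{\psi^\circ}{N'_k\psi^\circ}+O(\varepsilon),\qquad
q^*_k=\ip{\psi^\circ}{N_k\psi^\circ}+O(\varepsilon).
\]
By Lemmas~\ref{geometry} and~\ref{honest}, the two colourings of $U^\circ$ differ only at pairs $\{v^-,v\}$ with $|v|>2n/3$. So the two inner products differ by at most
\[
2\sum_{|v|>2n/3}\psi_v\psi_{v^-}\le\frac1{4z}\sum_{i>2n/3}(20z^2)^i=O(z^n)=O(\varepsilon).
\]
Here we used Lemma~\ref{tuning}(a), the inequality $20z^2\le z^{3/2}$, and \eqref{loss}. By \eqref{totals}, the remaining two coordinates of $q$ and $q^*$ also differ by $O(\varepsilon)$.

Thus $\|q-q^*\|=O(\varepsilon)$. Together with \eqref{value}, this proves \eqref{rigid} with an absolute constant $C$.
\end{proof}

\section{Computable reals vs.\ Tur\'an densities: A sufficient condition}
\label{main-sec}

Each large $M$ now gives a short interval of densities. Once the weights are scaled up, consecutive intervals overlap.

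\begin{theorem}
\label{main}
For every $r\ge3$ there is a $\delta_r>0$ such that every $\alpha\in[1-\delta_r,1]$ that is computable in subexponential time is the Tur\'an density of a finite family of $r$-graphs.
\end{theorem}

\begin{proof}
Take the palette, $C$, and $I_0$ from Theorem~\ref{boards}. Multiply the weights by a positive integer $N$ that makes them integers and makes $NI_0=[V_0,V_1]$ have length at least $2$. This multiplies the values of boards by $N$ and preserves $(C,m_0)$-rigidity.

Let $M\ge M_1$. The map $\alpha_M$ is affine and increasing, with rational coefficients. So by Theorems~\ref{transfer} and~\ref{boards}, every real in $[\alpha_M(V_0),\alpha_M(V_1)]$ that is computable in subexponential time lies in $\Pfin$.

As $M\to\infty$, formula \eqref{alphaM} gives
\[
M(1-A_M)\to\binom r2,\qquad
M^2(A_{M+1}-A_M)\to\binom r2,\qquad
M^2B_M\to(r-2)\binom r2 .
\]
Hence $\alpha_M(V_0)$ tends to $1$ from below, and
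\[
M^2\bigl(\alpha_M(V_1)-\alpha_{M+1}(V_0)\bigr)\to\binom r2\bigl((r-2)(V_1-V_0)-1\bigr)>0 .
\]
Choose $M_2\ge M_1$ so that $\alpha_M(V_0)<1$ and $\alpha_M(V_1)\ge\alpha_{M+1}(V_0)$ for all $M\ge M_2$. Put $\delta_r=1-\alpha_{M_2}(V_0)$.

Given $\alpha\in[1-\delta_r,1)$, take the largest $M\ge M_2$ with $\alpha_M(V_0)\le\alpha$. Then $\alpha<\alpha_{M+1}(V_0)\le\alpha_M(V_1)$, as required. Finally, $1$ is the Tur\'an density of the empty family.
\end{proof}

This answers Fox's question for every $r\ge3$.

\begin{corollary}
For every $r\ge3$, the set $\Pfin$ contains every algebraic number in $[1-\delta_r,1]$. It also contains the transcendental number $1-e^{-k}$ for every sufficiently large integer $k$.
\end{corollary}

Hatami and Norine \cite{HN11} showed that linear inequalities between graph homomorphism densities are undecidable. We obtain a similar statement for Tur\'an densities by letting a halting computation change the target by an amount that is exponentially small in its running time, as in \cite{AAFRR}.

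\begin{proposition}
For every $r\ge3$ there is a rational $\alpha$ such that the set of finite families $\cF$ of $r$-graphs with $\pi(\cF)=\alpha$ is not computably enumerable.
\end{proposition}

\begin{proof}
Keep the notation of the last proof, and fix $M\ge M_1$. Choose rationals $\alpha$ and $\eta>0$ with $[\alpha-\eta,\alpha]\subseteq[\alpha_M(V_0),\alpha_M(V_1)]$. Let $\beta_i=\alpha-\eta2^{-t}$ if the $i$th program halts on empty input after exactly $t$ steps, and let $\beta_i=\alpha$ if it never halts.

A single algorithm approximates $\beta_i$ within $2^{-n}$ in time polynomial in $n+i$. So from $i$ we can compute the input used in Lemma~\ref{tuning} for the target $\beta_i$, and a polynomial bound on its times $t_p$. From these we can compute suitable values of $n_0$, $m_0$, and $m=m_*m_0^2$. The resulting $r$-graph $T_i$ is computable uniformly in $i$, and $\pi(\cF_m(T_i))=\beta_i$.

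Let $T_{i,j}$ be the subgraph spanned by the first $j$ vertices of $T_i$, in a fixed computable enumeration. The family $\cF_m(T_{i,j})$ can be computed from $i$ and $j$. It contains $\cF_m(T_i)$, and equals it for all large $j$. So its Tur\'an density is at most $\beta_i$, with equality for large $j$. Hence the $i$th program never halts if and only if $\pi(\cF_m(T_{i,j}))=\alpha$ for some $j$. The set of programs that never halt is not computably enumerable, and the result follows.
\end{proof}

\section{Computable reals vs.\ Tur\'an densities: A necessary condition}
\label{nec-sec}

One might hope to extend Theorem~\ref{main} to all computable reals near $1$. A standard argument rules this out.

\begin{proposition}
Every member of $\Pfin$ can be approximated within $2^{-n}$ in time $2^{2^{O(n)}}$.
\end{proposition}

\begin{proof}
Let $\cF$ be finite, and let $\cF'$ be the finite family of homomorphic images of its members. Let $f(N)$ be the largest number of edges in an $\cF'$-free $r$-graph on $N$ vertices. Supersaturation gives $\pi(\cF')=\pi(\cF)$, and $f(N)/\binom Nr$ is nonincreasing (see \cite{Kee11} for both facts). Blow-ups of $\cF'$-free $r$-graphs are $\cF$-free. Hence
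\[
\frac{r!\,f(N)}{N^r}\le\pi(\cF)\le\frac{f(N)}{\binom Nr}.
\]
The two bounds differ by at most $\binom r2/N$. Take $N=r^22^n$ and find $f(N)$ by exhaustive search.
\end{proof}

By diagonalization, every interval of positive length contains computable reals that cannot be approximated this quickly, and these are not in $\Pfin$. Thus, for reals near $1$, computability in subexponential time is sufficient for membership in $\Pfin$, and computability in doubly exponential time is necessary. We leave open the exact characterization.

\begin{thebibliography}{AAFRR18}

\bibitem[AAFRR18]{AAFRR}
N.~L. Ackerman, J.~Avigad, C.~E. Freer, D.~M. Roy, and J.~M. Rute, \emph{On the computability of graphons}, arXiv:1801.10387 (2018).

\bibitem[BT12]{BT12}
R.~Baber and J.~Talbot, \emph{New Tur\'an densities for 3-graphs}, Electron. J. Combin. \textbf{19} (2012), no.~2.

\bibitem[Ber66]{Ber66}
R.~Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math. Soc. \textbf{66} (1966).

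\bibitem[BES73]{BES73}
W.~G. Brown, P.~Erd\H{o}s, and M.~Simonovits, \emph{Extremal problems for directed graphs}, J. Combin. Theory Ser. B \textbf{15} (1973), 77--93.

\bibitem[CG98]{CG98}
F.~Chung and R.~Graham, \emph{Erd\H{o}s on graphs: His legacy of unsolved problems}, A K Peters, 1998.

\bibitem[FR84]{FR84}
P.~Frankl and V.~R\"odl, \emph{Hypergraphs do not jump}, Combinatorica \textbf{4} (1984), 149--159.

\bibitem[HN11]{HN11}
H.~Hatami and S.~Norine, \emph{Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. \textbf{24} (2011), 547--565.

\bibitem[HM10]{HM10}
M.~Hochman and T.~Meyerovitch, \emph{A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. (2) \textbf{171} (2010), 2011--2038.

\bibitem[Kee11]{Kee11}
P.~Keevash, \emph{Hypergraph Tur\'an problems}, Surveys in combinatorics 2011, Cambridge Univ. Press, 2011.

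\bibitem[LP23]{LP23}
X.~Liu and O.~Pikhurko, \emph{Hypergraph Tur\'an densities can have arbitrarily large algebraic degree}, J. Combin. Theory Ser. B \textbf{161} (2023), 407--416.

\bibitem[LP26]{LP26}
X.~Liu and O.~Pikhurko, \emph{Intervals of hypergraph Tur\'an densities}, preprint (2026).

\bibitem[Pik14]{Pik14}
O.~Pikhurko, \emph{On possible Tur\'an densities}, Israel J. Math. \textbf{201} (2014), 415--454.

\bibitem[RS95]{RS95}
V.~R\"odl and A.~Sidorenko, \emph{On the jumping constant conjecture for multigraphs}, J. Combin. Theory Ser. A \textbf{69} (1995), 347--357.

\bibitem[She89]{She89}
J.~B. Shearer, \emph{On the distribution of the maximum eigenvalue of graphs}, Linear Algebra Appl. \textbf{114/115} (1989), 17--20.

\end{thebibliography}

\end{document}
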